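\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\pa}{\partial}
\newcommand{\db}{\bar\partial}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\wt}{\widetilde}
\newcommand{\R}{\mathbb R}
\newcommand{\EE}{\mathcal E}
\newcommand{\DD}{\mathcal D}
\newcommand{\VV}{\mathcal V}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\dist}{dist}

\title{The Hermitian-Yang-Mills Iteration on Arbitrary Bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper, we study the Hermitian-Yang-Mills (HYM) iteration on an arbitrary holomorphic vector bundle over a compact K\"ahler manifold. In an explicit gauge, the Chern connections converge to the Yang-Mills connection on the Harder-Narasimhan-Seshadri graded object, and the eigenvalues of the HYM tensors approach the Harder-Narasimhan slopes at the rate $1/m$. This rate is exact on every semistable bundle that is not polystable, while on polystable bundles the convergence is exponential. The main tool is a \L ojasiewicz inequality, with the optimal exponent $3/4$, that remains valid when the curvature concentrates. In the appendix, we apply it to the Yang-Mills flow.
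\end{abstract}

\maketitle

\section{Introduction}

Let $(X,\omega)$ be a compact connected K\"ahler manifold of complex dimension $n$, with volume form $dV=\omega^n/\int_X\omega^n$, and let $E\to X$ be a holomorphic vector bundle of rank $r$. If $F^h$ is the Chern curvature of a Hermitian metric $h$, we call $K^h=\ii\Lambda_\omega F^h$ its \emph{HYM tensor}. We normalize the degree and the slope of a torsion-free sheaf by
\[
\deg(\mathcal F)=\frac{2\pi n\int_Xc_1(\mathcal F)\wedge\omega^{n-1}}{\int_X\omega^n},\qquad \mu(\mathcal F)=\frac{\deg(\mathcal F)}{\rk(\mathcal F)} .
\]
With $\mu=\mu(E)$, the \emph{Hermitian-Einstein} equation then reads $K^h=\mu I_E$. By the Donaldson-Uhlenbeck-Yau theorem \cite{D1,D2,UY}, it is solvable exactly when $E$ is polystable. Li and Yau \cite{LY} extended this to Gauduchon metrics, that is, to Hermitian metrics with $\pa\db\omega^{n-1}=0$.

A general bundle has a Harder-Narasimhan-Seshadri filtration $0=E_0\subset E_1\subset\dots\subset E_l=E$, whose quotients $Q_j=E_j/E_{j-1}$ are stable torsion-free sheaves of nonincreasing slopes. Listing each $\mu(Q_j)$ with multiplicity $\rk Q_j$ gives the \emph{Harder-Narasimhan type} $\vec\mu=(\mu_1\geq\dots\geq\mu_r)$. The sheaf $\Gr(E)=\bigoplus Q_j$ is locally free outside an analytic set $Z$ of codimension at least two. Over $X\setminus Z$, we equip it with the direct sum of the Hermitian-Einstein metrics on the $Q_j^{**}$ constructed by Bando and Siu \cite{BS}.

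The iteration rests on the following recent result.

\begin{theorem}\textup{\bf (Wang-Yang-Yau \cite[Theorem 1.1]{WYY})}\label{wyy}
Let $\omega$ be K\"ahler or Gauduchon, and let $\lambda<\mu_r$. For each Hermitian metric $\xi$ on $E$, exactly one Hermitian metric $h$ satisfies $K^h=\lambda I_E+h^{-1}\xi$.
\end{theorem}

Here $h^{-1}\xi$ is the endomorphism defined by $\xi(v,w)=h(h^{-1}\xi\, v,w)$. Thus, any $\lambda<\mu_r$ and any metric $h_0$ determine a sequence $\{h_m\}$ by
\begin{equation}\label{it}
K_m=\lambda I_E+H_m,\qquad\text{where } K_m=K^{h_m},\quad H_m=h_m^{-1}h_{m-1},\quad m\geq1 .
\end{equation}
Set $\wt h_m=(\mu-\lambda)^mh_m$. For stable $E$, Cao, Sun and Zhang \cite{CSZ} proved that $\wt h_m$ converges to a Hermitian-Einstein metric when $\lambda=0$ and $\mu=1$. Fan, Xiong, Yang and Yau \cite{FXYY} proved this for stable $E$, every $\lambda<\mu$ and every Gauduchon metric.

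We remove the stability assumption. The metrics may then degenerate, so we look at their Chern connections. The maps
\[
g_m=H_1^{-1/2}H_2^{-1/2}\cdots H_m^{-1/2}:(E,h_m)\longrightarrow(E,h_0)
\]
are isometries, and hence $A_m=g_m\circ\nabla^{h_m}\circ g_m^{-1}$ is a unitary connection on $(E,h_0)$. We write $\vec\kappa(B)=(\kappa_1(B)\geq\dots\geq\kappa_r(B))$ for the eigenvalues of a self-adjoint endomorphism $B$.

\begin{theorem}\label{main1}
Let $E$ be any holomorphic vector bundle over a compact K\"ahler manifold. For every $\lambda<\mu_r$ and every $h_0$, there are a constant $C$ and a unitary connection $A_\infty$ of class $L^2$ such that the following hold.
\begin{enumerate}
\item[(a)] For all $m\geq1$,
\[
\|\vec\kappa(K_m)-\vec\mu\|_{L^2}\leq\frac Cm,\qquad \Big(\mu_r-\frac Cm\Big)I_E\leq K_m\leq\Big(\mu_1+\frac Cm\Big)I_E .
\]
\item[(b)] For all $m\geq1$, $\|A_m-A_\infty\|_{L^2}\leq Cm^{-1/2}$.
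\item[(c)] Over $X\setminus Z$, there is a unitary isomorphism $\Gr(E)\to(E,h_0)$ of class $W^{1,2}_{\rm loc}$ that takes the Chern connection of $\Gr(E)$ to $A_\infty$.
\end{enumerate}
\end{theorem}

The next result shows that the rate in (a) is optimal, and that the metrics detect the stability type of $E$. Let $\delta_m=\sup_X\max_i|\kappa_i(K_m)-\mu|$, and let $d_m$ be the least number with $e^{-d_m}h_0\leq\wt h_m\leq e^{d_m}h_0$. We write $a_m\asymp b_m$ if $C^{-1}b_m\leq a_m\leq Cb_m$ for all large $m$.

\begin{theorem}\label{main2}
In the setting of Theorem \ref{main1}:
\begin{enumerate}
\item[(i)] If $E$ is polystable, then $\wt h_m$ converges to a Hermitian-Einstein metric, exponentially fast in every $C^k$ norm.
\item[(ii)] If $E$ is semistable but not polystable, then $\delta_m\asymp1/m$ and $d_m\asymp\log m$.
\item[(iii)] If $E$ is not semistable, then $\delta_m\asymp1$ and $d_m\asymp m$.
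\end{enumerate}
\end{theorem}

When $Z\neq\emptyset$, the curvature of $A_m$ can concentrate, and the \L ojasiewicz-Simon inequality near a smooth critical point does not apply. We replace it by the following global inequality. A unitary connection $A$ is \emph{integrable} if $F_A$ has type $(1,1)$, and we set $K_A=\ii\Lambda_\omega F_A$.

\begin{theorem}\label{loj}
Fix a smooth Hermitian vector bundle over a compact K\"ahler manifold and a number $L>0$. There are a finite set $\VV\subset\R$ and a constant $C$ such that every integrable unitary connection $A$ with $\sup_X|K_A|\leq L$ satisfies
\[
\dist\big(\|K_A\|_{L^2}^2,\VV\big)^{3/4}\leq C\|\nabla_AK_A\|_{L^2}.
\]
\end{theorem}

\begin{rmk}
The exponent $3/4$ cannot be lowered; see Remark \ref{sharp}. It is the exponent in Neeman's inequality \cite{N} for the moment map of a finite-dimensional representation. On Riemann surfaces, R\aa de \cite{R} derived the convergence of the Yang-Mills flow from a \L ojasiewicz inequality.
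\end{rmk}

\begin{rmk}
For the Yang-Mills flow in higher dimensions, the limits along subsequences and modulo gauge were identified with $\Gr(E)^{**}$ by Daskalopoulos-Wentworth \cite{DW}, Jacob \cite{J} and Sibley \cite{S}; see \cite{CLZZ} for the non-K\"ahler case. For semistable $E$, precise logarithmic asymptotics of the metrics along the flow are due to Haiden-Katzarkov-Kontsevich-Pandit \cite{HKKP} on curves, and to Lam \cite{La} when $Z=\emptyset$. When $Z\ne\emptyset$, the rates obtained here appear to be new for the flow as well.
\end{rmk}

\begin{rmk}
Part (i) of Theorem \ref{main2} also holds for Gauduchon metrics (Theorem \ref{gau}), so it contains the convergence theorems of \cite{CSZ,FXYY} quoted above. Unlike \cite{FXYY}, we take the existence of Hermitian-Einstein metrics as known. We do not treat Higgs fields.
\end{rmk}

In Section \ref{s2}, we establish the monotonicity properties of the iteration and find the limit of $\vec\kappa(K_m)$. Section \ref{s3}, which is independent of the iteration, proves Theorem \ref{loj}. Theorems \ref{main1} and \ref{main2} are proved in Sections \ref{s4} and \ref{s5}. Section \ref{s6} records what remains true on Gauduchon manifolds, and the Appendix deals with the flow.

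\section{The HYM tensor under iteration}\label{s2}

\subsection{Notation}
In this section $\omega$ need only be Gauduchon; see \cite{Br} for the Harder-Narasimhan filtration in that case. Let $\Delta=g^{j\bar k}\pa_j\pa_{\bar k}$, so that $\int\Delta f=0$ for every function $f$. Integrals are taken with respect to $dV$, $|\cdot|$ is the Hilbert-Schmidt norm, and $\|\cdot\|$ is the $L^2$ norm. Unless we say otherwise, a tensor with index $m$ is measured and differentiated using $h_m$. Positive constants $c,C$ do not depend on $m$. For $\nu\in\R^r$, let $\ell_k(\nu)=\nu_1+\dots+\nu_k$, and put $\ell_k(B)=\ell_k(\vec\kappa(B))$.

If $H=h^{-1}h'$, $\nabla=\nabla^h$ and $\Box=g^{j\bar k}\pa_{\bar k}\nabla_j$, then
\begin{equation}\label{change}
\begin{split}
K^{h'}-K^h&=-g^{j\bar k}\pa_{\bar k}(H^{-1}\nabla_jH),\\
H(K^{h'}-K^h)&=-\Box H+g^{j\bar k}\pa_{\bar k}H\,H^{-1}\nabla_jH .
\end{split}
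\end{equation}
The trace of the last term is $|H^{-1/2}\nabla^{1,0}H|^2$.

If $\pi$ is the $h$-orthogonal projection onto a saturated subsheaf $\mathcal S\subset E$, then $\pi\in W^{1,2}$, and the Chern-Weil formula \cite{Ko,Br} states that
\begin{equation}\label{cw}
\deg\mathcal S=\int\tr(\pi K^h)-\|\db\pi\|^2 .
\end{equation}
Apply it to the $E_j$. Since $k\mapsto\int\ell_k(K^h)$ is concave, we get
\begin{equation}\label{maj}
\int\ell_k(K^h)\geq\ell_k(\vec\mu)\quad(1\leq k\leq r),\quad\text{with equality for }k=r .
\end{equation}
Summation by parts gives $\int\vec\mu\cdot(\vec\kappa(K^h)-\vec\mu)\geq0$, that is,
\begin{equation}\label{excess}
\|\vec\kappa(K^h)-\vec\mu\|^2\leq\|K^h\|^2-|\vec\mu|^2 .
\end{equation}

\subsection{The monotone quantities}
For a continuous function $u$, we say that $\Delta u(x)\geq a$ \emph{in the barrier sense} if some smooth $\underline u\leq u$ near $x$ has $\underline u(x)=u(x)$ and $\Delta\underline u(x)\geq a$. Write $K^h[v]=h(K^hv,v)/h(v,v)$.

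\begin{lemma}\label{barrier}
Let $u=\log\kappa_1(h^{-1}h')$, and let $v\in E_x$ be an eigenvector for $\kappa_1(h^{-1}h')$. Then $\Delta u(x)\geq K^h[v]-K^{h'}[v]$ in the barrier sense.
\end{lemma}

\begin{proof}
Extend $v$ to a local holomorphic section with $\nabla^hv(x)=0$, and take $\underline u=\log|v|_{h'}^2-\log|v|_h^2$. At $x$ we have $\Delta\log|v|^2_h=-K^h[v]$ and $\Delta\log|v|^2_{h'}\geq-K^{h'}[v]$.
\end{proof}

Part (a) below follows from the comparison principle of \cite{WYY}, and (b) and (c) are contained in \cite[Section 2]{FXYY}. We include the short proofs.

\begin{lemma}\label{mono}
Let $\{h_m\}$ and $\{h'_m\}$ solve \eqref{it}, and let $\EE_m=\|K_m\|^2$.
\begin{enumerate}
\item[(a)] If $h_0'\leq bh_0$, then $h_m'\leq bh_m$ for all $m$.
\item[(b)] For $m\geq1$, $\sup\kappa_1(K_m)$ is nonincreasing and $\inf\kappa_r(K_m)$ is nondecreasing. In particular, $cI_E\leq H_m\leq CI_E$.
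\item[(c)] $\EE_{m-1}-\EE_m\geq c\|\nabla K_m\|^2$.
\item[(d)] For each $k$, $\int\ell_k(K_m)$ is nonincreasing in $m\geq0$.
\item[(e)] For $m>n$,
\[
\sup_X\big(\kappa_1(K_m)-\mu_1\big)_++\sup_X\big(\mu_r-\kappa_r(K_m)\big)_+\leq C\max_{0\leq j\leq n}\|\vec\kappa(K_{m-j})-\vec\mu\| .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) At a maximum of $\kappa_1(h_m^{-1}h_m')$, Lemma \ref{barrier} gives $K^{h_m}[v]\leq K^{h_m'}[v]$. By \eqref{it}, this says $h_m'(v,v)/h_m(v,v)\leq h'_{m-1}(v,v)/h_{m-1}(v,v)$.

(b) Apply (a) to $\{h_m\}$ and $\{h_{m+1}\}$, in both orders and from any starting index.

(c) Both $K_{m-1}$ and $K_m$ are $h_{m-1}$-self-adjoint, and $\int\tr(K_{m-1}-K_m)=0$. Hence, by \eqref{change},
\[
\EE_{m-1}-\EE_m\geq2\int\tr\big(H_m(K_{m-1}-K_m)\big)=2\|H_m^{-1/2}\nabla^{1,0}K_m\|^2 .
\]

(d) Apply Lemma \ref{barrier} to the metrics induced by $h_m$ and $h_{m-1}$ on $\Lambda^kE$, with $v$ the wedge product of the top $k$ eigenvectors of $H_m$. We obtain a function $u$ with $\Delta u\geq f:=\ell_k(K_m)-\ell_k(K_{m-1})$ in the barrier sense. Since $f$ is Lipschitz, there is $\psi\in C^2$ with $\Delta\psi=f-\int f$. At a maximum of $u-\psi$ we find $\int f\leq0$.

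(e) The function $u_m=\log_+\big(\kappa_1(H_m)/(\mu_1-\lambda)\big)$ is comparable to $(\kappa_1(K_m)-\mu_1)_+$. Where $u_m>0$, Lemma \ref{barrier} gives $\Delta u_m\geq\kappa_1(K_m)-\kappa_1(K_{m-1})\geq-Cu_{m-1}$. Elsewhere $0$ is a barrier. By the maximum principle,
\[
u_m\leq G(u_m+Cu_{m-1}),\qquad G=(1-\Delta)^{-1}.
\]
The operator $G$ maps $L^p$ to $L^q$ for $2\leq p\leq q\leq\infty$ with $1/p-1/q\leq1/(2n)$. Using the inequality $n$ times gives $\sup u_m\leq C\max_{j\leq n}\|u_{m-j}\|$. For the smallest eigenvalue, use $\log_+\big((\mu_r-\lambda)\kappa_1(H_m^{-1})\big)$ and exchange $h_m$ and $h_{m-1}$ in Lemma \ref{barrier}.
\end{proof}

\subsection{The limiting eigenvalues}
Let $\Phi(\nu)=\sum_i\log(\nu_i-\lambda)$.

\begin{proposition}\label{type}
We have $\vec\kappa(K_m)\to\vec\mu$ in $L^2$, and $\frac1m\int\log\det(h_m^{-1}h_0)\to\Phi(\vec\mu)$.
\end{proposition}

\begin{proof}
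By Lemma \ref{mono}(d), $\int\vec\kappa(K_m)$ has a limit $\nu$, and $\nu_r>\lambda$ by Lemma \ref{mono}(b). By Lemma \ref{mono}(c), $\|\nabla K_m\|\to0$. Since $|\nabla\kappa_i(K_m)|\leq|\nabla K_m|$, the Poincar\'e inequality gives $\vec\kappa(K_m)\to\nu$ in $L^2$. Hence
\[
\frac1m\int\log\det(h_m^{-1}h_0)=\frac1m\sum_{j=1}^m\int\log\det H_j\longrightarrow\Phi(\nu).
\]
By Lemma \ref{mono}(a), this limit does not depend on $h_0$.

Li, Zhang and Zhang \cite[Theorem 1.3]{LZZ} proved that for every $\eps>0$ there is a metric $h$ with $\|\vec\kappa(K^h)-\vec\mu\|<\eps$. If we start the iteration there, then \eqref{maj} and Lemma \ref{mono}(d) give $|\nu-\vec\mu|\leq C\eps$. Therefore $\Phi(\nu)=\Phi(\vec\mu)$ for every initial metric. On the other hand, concavity, summation by parts and \eqref{maj} give
\[
\Phi(\nu)-\Phi(\vec\mu)\leq\sum_i\frac{\nu_i-\mu_i}{\mu_i-\lambda}
=\sum_{k<r}\Big(\frac1{\mu_k-\lambda}-\frac1{\mu_{k+1}-\lambda}\Big)\ell_k(\nu-\vec\mu)\leq0 .
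\]
The first inequality is strict unless $\nu=\vec\mu$.
\end{proof}

\section{The \L ojasiewicz inequality}\label{s3}

In this section $\omega$ is K\"ahler, $d=2n$, and $A$ is as in Theorem \ref{loj}. We drop the subscript $A$. Constants depend only on $(X,\omega)$, the smooth bundle and $L$. We denote geodesic balls by $B_s(x)$ and fix a small radius $s_0$.

The idea is that a gap in the spectrum of $K$ defines a subbundle outside a small set. Its first Chern form can be corrected to a closed integral form on $X$, at a cost that is quadratic in $\nabla K$.

\subsection{The Morrey estimates}
The first lemma is a version of Price's monotonicity formula \cite{P}.

\begin{lemma}\label{price}
We have $\int_{B_s(x)}|F|^2\leq Cs^{d-4}$ for all $x\in X$ and $s\leq 2s_0$.
\end{lemma}

\begin{proof}
Write $|F|^2=\sum|F_{j\bar k}|^2$ in a unitary frame. The number $\|F\|^2-\|K\|^2$ is topological, so $\|F\|\leq C$. This settles $n\leq2$.

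Let $n\geq3$, and let $\xi$ be a real $(1,1)$-form with eigenvalues $\xi_j$. In a frame that diagonalizes $\xi$, the form $\tr(F\wedge F)\wedge\xi\wedge\omega^{n-3}/(n-3)!$ equals $\omega^n/n!$ times
\begin{equation}\label{stress}
\Big(\sum_j\xi_j\Big)\big(|F|^2-|K|^2\big)-2\sum_j\xi_j\Big(\sum_k|F_{j\bar k}|^2-\tr(F_{j\bar j}K)\Big).
\end{equation}
If $\xi$ is exact, this has integral zero.

Choose holomorphic coordinates centered at $x$ with $g_{j\bar k}(x)=\delta_{jk}$, and a nonincreasing cutoff $\zeta$ equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. Take $\xi=-\ii\pa\db\int_{|z|^2}^\infty\zeta(t/s^2)\,dt$, and put
\[
\alpha=\zeta(|z|^2/s^2),\qquad\beta=-(|z|^2/s^2)\,\zeta'(|z|^2/s^2)\geq0 .
\]
Up to errors $O(s(\alpha+\beta))$, the eigenvalues of $\xi$ are $\alpha-\beta,\alpha,\dots,\alpha$. Since $|F|\leq s|F|^2+s^{-1}$, the expression \eqref{stress} is at least
\[
\big((n-2)\alpha-\beta\big)|F|^2-C(\alpha+\beta)\big(s|F|^2+s^{-1}\big).
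\]
The function $I(s)=\int\alpha|F|^2$ satisfies $sI'=2\int\beta|F|^2$. For small $s$ we thus get $sI'\geq(d-4-Cs)I-Cs^{d-1}$, so $(e^{Cs}s^{4-d}I)'\geq-C's^2$. Integrating up to a fixed radius proves the lemma.
\end{proof}

\begin{lemma}\label{four}
Let $P$ be a smooth endomorphism with $|P|+|\nabla^*\nabla P|\leq3\sqrt r$, and set $w=1+|F|+|\nabla P|^2$. Then
\begin{equation}\label{morrey}
M(x,s):=\int_{B_s(x)}w^2\leq Cs^{d-4}\qquad(s\leq s_0).
\end{equation}
\end{lemma}

\begin{proof}
Let $\zeta$ be a cutoff supported in $B_{2s}(x)$, equal to $1$ on $B_s(x)$, with $|\nabla\zeta|\leq C/s$. Set
\[
\psi=\zeta^2\nabla P,\qquad J=\int\zeta^4|\nabla P|^4,\qquad R=\int\big(\zeta^4(1+|F|^2)+|\nabla\zeta|^4\big).
\]
Integration by parts gives
\[
J=\int\langle P,\nabla^*(|\psi|^2\nabla P)\rangle\leq CJ^{1/2}\big(R^{1/2}+\|\nabla\psi\|\big).
\]
Since $d_A\nabla P=[F,P]$, we have $|d_A\psi|+|d_A^*\psi|\leq C\zeta^2(1+|F|)+C\zeta|\nabla\zeta||\nabla P|$. The Weitzenb\"ock formula then yields
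\[
\|\nabla\psi\|^2\leq\|d_A\psi\|^2+\|d_A^*\psi\|^2+C\int(1+|F|)|\psi|^2\leq C\big(R+R^{1/2}J^{1/2}\big).
\]
Hence $J\leq CR$, and $R\leq Cs^{d-4}$ by Lemma \ref{price}.
\end{proof}

\subsection{The integrality estimate}
Fix a smooth function $\vartheta:\R\to[0,1]$ equal to $0$ on $(-\infty,\frac14]$ and to $1$ on $[\frac34,\infty)$. On Hermitian matrices, $P\mapsto\vartheta(P)$ is smooth and Lipschitz.

\begin{proposition}\label{integral}
There is a finite set $\DD\subset\R$, independent of $A$, such that every self-adjoint $P$ as in Lemma \ref{four} satisfies
\[
\dist\Big(\int\tr\big(\vartheta(P)K\big),\DD\Big)\leq C\int\big(|\nabla P|^2+|P^2-P|^2\big).
\]
\end{proposition}

The proof combines an inequality of Fefferman-Phong type \cite{Fe}, an averaging argument in the spirit of Federer-Fleming \cite{FF}, and Whitney forms \cite{Wh}.

\begin{proof}
Let $\eta>0$ be any upper bound for the integral on the right. We will have $0\in\DD$, so we may assume that $\eta$ is smaller than any given constant. Put $p=\vartheta(P)$, $u=|P^2-P|^2$ and
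\[
\Theta=\frac{\ii}{2\pi}\tr\big(pF+p\,\nabla p\wedge\nabla p\big).
\]
On $\Omega=\{u<1/100\}$, no eigenvalue of $P$ lies in $[\frac14,\frac34]$. There $p$ is a projection and $\Theta$ is the first Chern form of its image. So $\Theta|_\Omega$ is closed and has integer periods. On all of $X$, using the Bianchi identity, we have
\begin{equation}\label{point}
|\Theta|\leq Cw,\qquad|d\Theta|\leq Cw|\nabla P|,\qquad|\nabla u|\leq C\sqrt u\,|\nabla P| .
\end{equation}
We will find a closed form $\Theta'$ on $X$ with integer periods such that
\begin{equation}\label{goal}
\Theta=\Theta'+e+(\text{an exact form}),\qquad\|e\|_{L^1}\leq C\eta .
\end{equation}
This suffices. Indeed, $\|\Theta\|_{L^1}\leq C$, so $[\Theta']$ lies in a fixed bounded, hence finite, subset of the integral lattice of $H^2(X,\R)$. Let $\DD$ consist of $0$ and the degrees of these classes. Then
\[
\int\tr(pK)=2\pi\int\Lambda_\omega\Theta+O(\eta)=2\pi\int\Lambda_\omega\Theta'+O(\eta),
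\]
and $2\pi\int\Lambda_\omega\Theta'\in\DD$.

\medskip
\noindent$\bullet$ \textbf{The scale function.}
Let $\delta>0$ be a small constant, to be fixed in the next step. Let $\rho_0(z)$ be the supremum of the radii $s$ with $\int_{B_s(z)}u>\delta s^d$, or $0$ if there are none. Then $\rho_0\leq(\eta/\delta)^{1/d}$. Define
\[
\rho(x)=\sqrt\eta+\sup_z\Big(\rho_0(z)-\frac{\dist(x,z)}{100}\Big).
\]
This function is $\frac1{100}$-Lipschitz and larger than $\rho_0$. We take $\eta$ so small that $\rho\leq s_0/1000$. By the definition of $\rho_0$,
\begin{equation}\label{good}
\int_{B_{10\rho(x)}(x)}u\leq\delta\,(10\rho(x))^d .
\end{equation}
We claim that
\begin{equation}\label{hardy}
\int\rho^2w^2\leq C\eta/\delta .
\end{equation}

If $\rho(x)>\sqrt\eta$, there is a ball $B_t(z)$ with $\int_{B_t(z)}u>\delta t^d$ and $t-\dist(x,z)/100>(\rho(x)-\sqrt\eta)/2$. It lies in $B_s(x)$ for $101t\leq s\leq202t$. Therefore, for every $x$,
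\[
(\rho(x)-\sqrt\eta)^2\leq\frac C\delta\int_0^{s_0}s^{1-d}\Big(\int_{B_s(x)}u\Big)ds .
\]
Set
\[
V(y)=\int_0^{s_0}s^{1-d}M(y,s)\,ds,\qquad W(y)=\int_0^{s_0}s^{2-d}M(y,s)\,ds .
\]
By Fubini's theorem, \eqref{hardy} will follow from $J:=\int uV\leq C\eta$. Note that $J<\infty$, since $w$ is continuous.

Splitting the integral for $W$ at $s=t$ and using \eqref{morrey}, we get $W\leq tV+C/t$ for all $t>0$. Thus $W\leq C\sqrt V$. Differentiating the mean of $u$ over $B_s(x)$ with respect to $s$, in normal coordinates, gives
\[
s^{-d}\int_{B_s(x)}u\leq C\int_Xu+C\int_s^{s_0}t^{-d}\Big(\int_{B_t(x)}|\nabla u|\Big)dt .
\]
Multiply by $s\,w(x)^2$ and integrate in $s$ and $x$. By \eqref{point},
\[
J\leq C\eta+C\int|\nabla u|\,W\leq C\eta+C\int|\nabla P|\sqrt{uV}\leq C\eta+C\sqrt{\eta J}.
\]
This proves \eqref{hardy}.

\medskip
\noindent$\bullet$ \textbf{The choice of simplices.}
The constants in this step do not depend on $\delta$. Choose a maximal family of disjoint balls $B_{\rho_i/10}(z_i)$, where $\rho_i=\rho(z_i)$, and let $B_i=B_{\rho_i}(z_i)$. By the Lipschitz bound, the balls $\frac12B_i$ cover $X$, we have $0.9\rho_i\leq\rho\leq1.1\rho_i$ on $10B_i$, and each $10B_i$ meets at most $C$ of the $10B_j$. Let $\{\chi_i\}$ be a partition of unity subordinate to $\{B_i\}$ with $|d\chi_i|\leq C/\rho_i$.

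Fix an isometric embedding of $X$ in a Euclidean space, with nearest point projection $\varpi$. Choose points $x_i\in B_i$ independently and uniformly at random. For $I=(i_0,\dots,i_q)$ with $q\leq3$ and $B_I=B_{i_0}\cap\dots\cap B_{i_q}\neq\emptyset$, define a singular simplex by
\[
T_I(t)=\varpi\Big(\sum_at_ax_{i_a}\Big),\qquad t\in\triangle^q .
\]
For a chain $\Sigma$ in $B_I$, let $T_I*\Sigma$ be the image under $\varpi$ of the linear join of $[x_{i_0},\dots,x_{i_q}]$ and $\Sigma$. Integration over the barycentric coordinates defines on $B_I$ a $(1-q)$-form $a_I$ for $q\leq1$, and a $(2-q)$-form $b_I$ for $q\leq2$, such that
\[
\int_\Sigma a_I=\int_{T_I*\Sigma}\Theta,\qquad\int_\Sigma b_I=\int_{T_I*\Sigma}d\Theta .
\]

Suppose that $y_a$ are at most four independent uniform points, each in a ball $B_j$ that meets $B_i$, and fix barycentric coordinates $t_a$. Then $\varpi(\sum t_ay_a)$ lies in $10B_i$ and has probability density at most $C\rho_i^{-d}$. Indeed, some $t_a\geq\frac14$, and since $s_0$ is small, the point is a uniformly bi-Lipschitz function of that $y_a$. Also, derivatives in $t$ are $O(\rho_i)$. With $i=i_0$, we deduce from \eqref{good} and \eqref{morrey} that
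\begin{equation}\label{expect}
\begin{gathered}
\mathbb E\int_{\triangle^q}u\circ T_I\leq C\delta,\qquad
\mathbb E\int_{\triangle^q}|\nabla(u\circ T_I)|^4\leq C\rho_i^{4-d}\int_{10B_i}|\nabla P|^4\leq C,\\
\mathbb E\int_{B_I}|b_I|\leq C\rho_i^{q+1}\int_{10B_i}|d\Theta|\qquad(q\leq2).
\end{gathered}
\end{equation}
For the last bound, regard the variable of integration as one more uniform point of $B_i$.

We can choose the $x_i$ so that all the bounds \eqref{expect} hold without the expectations. Each $x_i$ occurs in at most $N_0\leq C$ of these nonnegative random variables. Fix the points one at a time. By Markov's inequality, $x_i$ can be chosen so that none of the $N_0$ conditional expectations grows by more than the factor $N_0+1$. Each variable involves at most four points, so its final value is at most $(N_0+1)^4$ times its expectation.

Since $q\leq3$, the second bound in \eqref{expect} controls the $C^{1/4}$ seminorm of $u\circ T_I$. By the first bound, we can now fix $\delta$ so small that $u\circ T_I<1/100$. Thus \emph{every simplex $T_I$ lies in $\Omega$}.

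\medskip
\noindent$\bullet$ \textbf{The closed form.}
The numbers $a_{ijk}=\int_{T_{ijk}}\Theta$ form an alternating $2$-cochain on the nerve of $\{B_i\}$. It is a cocycle, because the tetrahedra lie in $\Omega$. It takes integer values on integral $2$-cycles, because these are mapped to cycles in $\Omega$. The form
\[
\Theta'=\sum_{i,j,k}a_{ijk}\,\chi_i\,d\chi_j\wedge d\chi_k
\]
is the pull-back of the Whitney form of this cocycle under the map $(\chi_i)$ from $X$ to the nerve. Hence $\Theta'$ is closed and has integer periods.

Stokes' theorem on the joins gives
\[
\Theta=da_i+b_i,\qquad a_j-a_i=b_{ij}-da_{ij},\qquad a_{jk}-a_{ik}+a_{ij}=a_{ijk}+b_{ijk}.
\]
Write $\equiv$ for equality modulo exact forms. Using $\sum\chi_i=1$ and $\sum d\chi_i=0$, we obtain
\begin{align*}
\Theta&\equiv\sum\chi_ib_i-\sum\chi_i\,d\chi_j\wedge(a_j-a_i)\\
&\equiv\sum\chi_ib_i-\sum\chi_i\,d\chi_j\wedge b_{ij}+\sum a_{jk}\,d\chi_j\wedge d\chi_k=\Theta'+e,
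\end{align*}
where
\[
e=\sum\chi_ib_i-\sum\chi_i\,d\chi_j\wedge b_{ij}+\sum b_{ijk}\,\chi_i\,d\chi_j\wedge d\chi_k .
\]
Finally, \eqref{expect}, \eqref{point} and \eqref{hardy} give
\[
\|e\|_{L^1}\leq C\sum_i\rho_i\int_{10B_i}|d\Theta|\leq C\int\rho\,w\,|\nabla P|\leq C\eta .
\]
This proves \eqref{goal}.
\end{proof}

\subsection{The proof of Theorem \ref{loj}}
Let $\eps=\|\nabla K\|^2$, $\bar\kappa=\int\vec\kappa(K)\in\R^r$ and $\gamma_k=\bar\kappa_k-\bar\kappa_{k+1}$. By the Poincar\'e inequality and the bound on $K$,
\begin{equation}\label{var}
\|K\|^2-|\bar\kappa|^2=\|\vec\kappa(K)-\bar\kappa\|^2\leq C\min(\eps,1).
\end{equation}

\begin{lemma}\label{gap}
If $\gamma_k>0$, then $\dist(\ell_k(\bar\kappa),\DD)\leq C\eps/\gamma_k^2$.
\end{lemma}

\begin{proof}
Put $\eta=\eps/\gamma_k^2$ and $P_0=\vartheta\big((K-\bar\kappa_{k+1}I_E)/\gamma_k\big)$, so that $\|\nabla P_0\|^2\leq C\eta$. Let $P$ solve $P+\nabla^*\nabla P=P_0$. The maximum principle for $|P|^2$ gives $|P|\leq\sqrt r$, so Lemma \ref{four} applies to $P$. Since $P$ minimizes $\|P-P_0\|^2+\|\nabla P\|^2$, this quantity is at most $C\eta$.

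By \eqref{var} and Chebyshev's inequality, outside a set of measure at most $C\eta$ we have $|\vec\kappa(K)-\bar\kappa|<\gamma_k/4$ and $|P-P_0|<\frac14$. At such a point, $P_0$ is the projection onto the top $k$ eigenvectors of $K$, and $p=\vartheta(P)$ is a projection. Moreover,
\[
|P^2-P|+|p-P_0|\leq C|P-P_0| .
\]
With respect to the splitting defined by $P_0$, the diagonal blocks of $p-P_0$ agree up to sign with those of $(p-P_0)^2$. As $K$ commutes with $P_0$, it follows that
\[
|\tr(pK)-\ell_k(K)|\leq C|P-P_0|^2 .
\]
On the exceptional set, all these quantities are bounded. Hence $\|P^2-P\|^2\leq C\eta$ and $|\int\tr(pK)-\ell_k(\bar\kappa)|\leq C\eta$. Now apply Proposition \ref{integral}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{loj}]
Let $\mathcal I=\{1\le k<r:\gamma_k>\eps^{1/3}\}$. For $k\in\mathcal I$, choose $D_k\in\DD$ with
\[
|\ell_k(\bar\kappa)-D_k|\leq C\eps/\gamma_k^2\leq C\eps^{1/3}.
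\]
Define $\nu\in\R^r$ by requiring $\ell_k(\nu)=D_k$ for $k\in\mathcal I$, $\nu_k=\nu_{k+1}$ for the other $k<r$, and $\ell_r(\nu)=\ell_r(\bar\kappa)=\deg E$. Only finitely many vectors $\nu$ can arise. Let $\VV$ be the set of their squared lengths.

On each block of indices cut out by $\mathcal I$, the entries of $\bar\kappa$ differ by at most $r\eps^{1/3}$. Hence $|\bar\kappa-\nu|\leq C\eps^{1/3}$, and $|\nu_k-\nu_{k+1}|\leq C\gamma_k$ for $k\in\mathcal I$. Summation by parts gives
\[
|\bar\kappa|^2-|\nu|^2=|\bar\kappa-\nu|^2+2\sum_{k\in\mathcal I}(\nu_k-\nu_{k+1})\big(\ell_k(\bar\kappa)-D_k\big).
\]
Each term of the sum has absolute value at most $C\eps/\gamma_k\leq C\eps^{2/3}$. Together with \eqref{var}, this yields $\big|\|K\|^2-|\nu|^2\big|\leq C\eps^{2/3}$.
\end{proof}

\section{Convergence of the sequence $\{A_m\}$}\label{s4}

We now prove Theorem \ref{main1}.

\subsection{The rate of convergence}
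Let $e_m=\EE_m-|\vec\mu|^2$. By Lemma \ref{mono} and Proposition \ref{type}, $e_m$ decreases to $0$, $\|\nabla K_m\|\to0$, and Theorem \ref{loj} applies to all $A_m$ with the same $L$. So $|\vec\mu|^2\in\VV$, and for large $m$ it is the point of $\VV$ nearest to $\EE_m$. Hence there is $m_0\geq1$ such that
\begin{equation}\label{rec}
e_m+c\,e_m^{3/2}\leq e_{m-1}\qquad(m>m_0).
\end{equation}
Choose $B$ with $c\sqrt B\geq6$ and $e_m\leq B/m^2$ for $1\le m\leq m_0$. If $m>m_0$ and $e_m>B/m^2$, then \eqref{rec} gives $e_{m-1}>Bm^{-2}(1+6/m)\geq B/(m-1)^2$. By induction, $e_m\leq B/m^2$ for all $m\ge1$. Part (a) now follows from \eqref{excess} and Lemma \ref{mono}(e).

Since $g_{m-1}=g_mH_m^{1/2}$, the $(0,1)$-part of $A_m-A_{m-1}$ is
\[
-g_mH_m^{1/2}\,\db(H_m^{-1/2})\,g_m^{-1}.
\]
Both connections are unitary, so $\|A_m-A_{m-1}\|\leq C\|\nabla K_m\|$, where connections are measured with $h_0$. By Lemma \ref{mono}(c) and the Cauchy-Schwarz inequality,
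\[
\sum_{m<j\leq2m}\|A_j-A_{j-1}\|\leq C\sqrt{m\,e_m}\leq Cm^{-1/2}.
\]
Summing over dyadic intervals proves part (b).

\subsection{The limit}\label{limit}
As in \cite{D1,DW,J,S}, we identify the limit by means of normalized holomorphic maps. We use two results of Bando and Siu \cite[Theorems 2 and 3]{BS}. A stable reflexive sheaf has a Hermitian-Einstein metric with $L^2$ curvature on its locally free locus. For such a metric, local sections of the sheaf and of its dual have locally bounded norm.

Fix $j$, let $k=\rk E_{j-1}$, and give the line bundle $\det E_{j-1}$ a Hermitian-Einstein metric. Consider the holomorphic maps
\[
\sigma:\det E_{j-1}\to\Lambda^kE,\qquad\psi:\det E_{j-1}\otimes Q_j\to\Lambda^{k+1}E,\quad\psi(v)=\sigma\wedge v .
\]
Their norms are bounded on $X\setminus Z$. Let $\sigma_m$ and $\psi_m$ be their positive multiples whose norms with respect to $h_m$ have supremum $1$.

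The source of $\psi$ has HYM tensor $\ell_{k+1}(\vec\mu)I$. That of its target is at most $\ell_{k+1}(K_m)I$. So the Bochner formula gives
\[
\Delta|\psi_m|^2\geq|\nabla\psi_m|^2-C|\vec\kappa(K_m)-\vec\mu|
\]
on $X\setminus Z$. Since $|\psi_m|$ is bounded and $Z$ is polar, this holds on $X$ in the sense of distributions. Integration and Green's formula give
\[
\|\nabla\psi_m\|^2\leq C\|\vec\kappa(K_m)-\vec\mu\|,\qquad1-\|\psi_m\|^2\leq C\|\vec\kappa(K_m)-\vec\mu\|_{L^{2n}}\to0 .
\]
The same estimates hold for $\sigma_m$.

Let $f_{j,m}:Q_j\to E$ be $\sqrt{\rk Q_j}$ times the contraction of $\psi_m$ with the adjoint of $\sigma_m$. Explicitly,
\begin{equation}\label{fm}
f_{j,m}(v)=\sqrt{\rk Q_j}\;\frac{|\sigma|^2}{\sup|\sigma|\,\sup|\psi|}\;v^\perp,
\end{equation}
where the norms are taken with $h_m$, and $v^\perp\in E_j$ is the lift of $v$ that is $h_m$-orthogonal to $E_{j-1}$. We have $|f_{j,m}|^2=\rk Q_j\,|\sigma_m|^2|\psi_m|^2\to\rk Q_j$ in measure, and the images for different $j$ are orthogonal. The map $f_m=\bigoplus_jf_{j,m}:\Gr(E)\to E$ satisfies
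\begin{equation}\label{fest}
|f_m|\leq C,\qquad\|\nabla f_m\|^2\leq C\|\vec\kappa(K_m)-\vec\mu\|\to0 .
\end{equation}

Since $A_m\to A_\infty$ in $L^2$, the maps $g_mf_m$ are bounded in $W^{1,2}_{\rm loc}(X\setminus Z)$. Every subsequence therefore has a further subsequence converging weakly and almost everywhere to a bounded map $f=\bigoplus f^{(j)}$. By \eqref{fest}, $f$ intertwines the connection of $\Gr(E)$ with $A_\infty$. Thus $f^{(j)*}f^{(j)}$ is a parallel endomorphism of $Q_j|_{X\setminus Z}$. It extends holomorphically to the stable sheaf $Q_j^{**}$, so it is scalar. Its trace is $\rk Q_j$, so it is the identity. The images of the $f^{(j)}$ are orthogonal, and hence $f$ is unitary. This proves part (c) and completes the proof of Theorem \ref{main1}. The argument also shows that
\begin{equation}\label{fiso}
f_m^*f_m\to I\quad\text{in measure.}
\end{equation}

\section{Behavior of the sequence $\{\wt h_m\}$}\label{s5}

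In this section we prove Theorem \ref{main2}. Let $\tau=\mu-\lambda$ and $S_m=K_m-\mu I_E$. By \eqref{it} and Lemma \ref{mono}(b), $\delta_m$ is nonincreasing for $m\geq1$, and
\begin{equation}\label{step}
\wt h_m^{-1}\wt h_{m-1}=I_E+S_m/\tau,\qquad d_m\leq d_{m-1}+C\delta_m .
\end{equation}
If $E$ is semistable, put $y_m=\|S_m\|$, so that $y_m^2=\EE_m-r\mu^2$. Lemma \ref{mono} and Proposition \ref{type} then give
\begin{equation}\label{ss}
y_m\searrow0,\qquad\delta_m\leq Cy_{m-n},\qquad c\|\nabla S_m\|^2\leq y_{m-1}^2-y_m^2 .
\end{equation}

\subsection{The polystable case}\label{poly}
Let $h_*$ be a Hermitian-Einstein metric. In this subsection, norms and derivatives refer to $h_*$. The sequence $\tau^{-m}h_*$ solves \eqref{it}, so $U_m=h_*^{-1}\wt h_m$ satisfies $cI_E\leq U_m\leq CI_E$ by Lemma \ref{mono}(a). By \eqref{change},
\begin{equation}\label{U}
\tau(U_{m-1}-U_m)=-\Box U_m+g^{j\bar k}\pa_{\bar k}U_m\,U_m^{-1}\nabla_jU_m .
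\end{equation}
Taking the trace and integrating gives $\sum\|\nabla U_m\|^2<\infty$. Let $\Pi$ be the $L^2$ projection onto parallel endomorphisms. For parallel $b$ we have $\int\tr(b\,\Box U_m)=\int\Delta\tr(bU_m)=0$, so
\begin{equation}\label{Pi}
|\Pi U_m-\Pi U_{m-1}|\leq C\|\nabla U_m\|^2 .
\end{equation}
Also, $V_m=U_m-\Pi U_m$ satisfies $\|V_m\|\leq C\|\nabla U_m\|$. Hence $U_m$ converges in $L^2$ to a positive parallel endomorphism. After changing $h_*$ by this endomorphism, we may assume that the limit is $I_E$.

By Lemma \ref{barrier}, both functions $u=\log_+\kappa_1(U_m^{\pm1})$ satisfy $\Delta u\geq-\delta_m$ in the barrier sense. As in Lemma \ref{mono}(e), we get $\sup u\leq C(\|u\|+\delta_m)\to0$. So $U_m\to I_E$ and $V_m\to0$ uniformly. Pairing \eqref{U} with $V_m$, we find for large $m$ that
\[
\tau\big(\|V_{m-1}\|-\|V_m\|\big)\|V_m\|\geq\big(1-C\sup|V_m|\big)\|\nabla^{1,0}V_m\|^2\geq c\|\nabla V_m\|^2\geq c'\|V_m\|^2 .
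\]
Thus $\|V_m\|$ and $\|\nabla V_m\|$ decay exponentially. By \eqref{Pi}, so does $\|U_m-I_E\|$.

For the higher order estimates, let $W_m=U_m-I_E$ and $p>2n$. The $L^p$ estimate for \eqref{U} and the Gagliardo-Nirenberg inequality give
\[
\|W_m\|_{W^{2,p}}\leq C\big(1+\|\nabla W_m\|_{L^{2p}}^2\big)\leq C\big(1+\sup|W_m|\,\|W_m\|_{W^{2,p}}\big).
\]
Since $\sup|W_m|\to0$, the $W_m$ are bounded in $W^{2,p}$, hence in some $C^{1,\alpha}$. Schauder estimates for \eqref{U} then bound them in every $C^k$. Interpolation with the $L^2$ decay proves part (i).

\subsection{The semistable case}
Suppose that $E$ is semistable but not polystable.

\begin{lemma}\label{nonsplit}
We have $\delta_m\geq c\,e^{-2d_m}$.
\end{lemma}

\begin{proof}
Some saturated subsheaf $\mathcal S\subset E$ of slope $\mu$ is not a direct summand, for otherwise $E$ would be polystable by induction on the rank. Consider the $L^2$ endomorphisms that, almost everywhere, map $E$ into $\mathcal S$ and restrict to the identity on $\mathcal S$. They form a closed affine subspace disjoint from $H^0(X,\End E)$. The latter space is finite-dimensional, so the two are at positive distance.

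Let $\pi_m$ be the $h_m$-orthogonal projection onto $\mathcal S$. The elliptic estimate for $\db$ now gives $\|\db\pi_m\|_{h_0}\geq c$. By \eqref{cw},
\[
r\delta_m\geq\|\db\pi_m\|_{h_m}^2\geq e^{-2d_m}\|\db\pi_m\|_{h_0}^2 .\qedhere
\]
\end{proof}

Theorem \ref{main1}(a) gives $\delta_m\leq C/m$. With \eqref{step} and Lemma \ref{nonsplit}, this yields $d_m\asymp\log m$. Since $y_m\leq\sqrt r\,\delta_m$, the next lemma completes the proof of part (ii).

\begin{lemma}\label{lower}
We have $y_m\geq c/m$ for all large $m$.
\end{lemma}

\begin{proof}
Note that $y_m>0$, since $E$ has no Hermitian-Einstein metric. Let $\mathcal P$ be the finite-dimensional space of parallel endomorphisms of $\Gr(E)|_{X\setminus Z}$. With $f_m$ as in Section \ref{limit}, define a linear functional on $\mathcal P$ by
\[
x_m(b)=\int\tr\big(S_m\,f_mbf_m^*\big).
\]
Clearly $|x_m|\leq Cy_m$.

First, we claim that there is $\gamma>0$ such that, for large $m$,
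\begin{equation}\label{low}
\|\nabla S_m\|\leq\gamma y_m\quad\Longrightarrow\quad|x_m|\geq\gamma y_m .
\end{equation}
Otherwise, $\|\nabla S_m\|/y_m\to0$ and $|x_m|/y_m\to0$ along a subsequence. By the Kato and Sobolev inequalities, $|S_m|/y_m$ is then bounded in $L^p$ for some $p>2$. By \eqref{fest} and \eqref{fiso}, the endomorphisms $b_m=f_m^*S_mf_m/y_m$ of $\Gr(E)$ are bounded in $L^p$, with $\|b_m\|\to1$ and $\|\nabla b_m\|_{L^1}\to0$. A subsequence converges in $L^1_{\rm loc}(X\setminus Z)$, hence in $L^2$, to a self-adjoint $b\in\mathcal P$ of norm $1$. Then $x_m(b)/y_m=\int\tr(b_mb)\to1$, a contradiction.

Second, we claim that
\begin{equation}\label{drift}
|x_m-x_{m-1}|\leq C\big(\sqrt{\delta_m}\,\|\nabla S_m\|+\delta_my_{m-1}\big).
\end{equation}
Let $|b|=1$ and $\beta_m=f_mbf_m^*$. By \eqref{fest}, $\beta_m$ is bounded and lies in $W^{1,2}(X)$, with $\|\nabla\beta_m\|\leq C\sqrt{\delta_m}$. Integrating by parts in the first formula of \eqref{change} gives
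\[
\Big|\int\tr\big((S_m-S_{m-1})\beta_m\big)\Big|\leq C\sqrt{\delta_m}\,\|\nabla S_m\| .
\]
By \eqref{fm}, $\beta_m$ is unchanged if $h_m$ is replaced by $\wt h_m$. By \eqref{step}, passing from $\wt h_{m-1}$ to $\wt h_m$ changes each factor in \eqref{fm}, and the adjoint, by a relative error $O(\delta_m)$. Hence $|\beta_m-\beta_{m-1}|\leq C\delta_m$, and \eqref{drift} follows.

Call $m$ \emph{good} if $\|\nabla S_m\|\leq\gamma y_m$. There are infinitely many good indices. Otherwise $y_m$ and $\delta_m$ would decay exponentially by \eqref{ss}, and $d_m$ would be bounded.

Let $m$ be good and large, and let $N=\lfloor c_1/\delta_m\rfloor$ for a small constant $c_1$. By \eqref{drift} and \eqref{ss},
\[
|x_{m+N}-x_m|\leq C\big(\sqrt{N\delta_m}+N\delta_m\big)y_m\leq\gamma y_m/2 .
\]
So \eqref{low} gives $y_{m+N}\geq c_2y_m$. By \eqref{ss}, some $m'\in[m+N/2,m+N]$ has $\|\nabla S_{m'}\|^2\leq Cy_m^2/N$. Since $N$ is large, $m'$ is good and $m'-n\geq m$. Therefore
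\[
y_{m'}\geq c_2y_m,\qquad m'\geq c/\delta_m,\qquad\delta_{m'}\leq Cy_m\leq Cy_{m'}/c_2 .
\]
Repeating this, we get indices $m_1<m_2<\cdots$ with $y_{m_{i+1}}\geq c_2y_{m_i}$ and $m_{i+1}\geq c/y_{m_i}$. For $m_{i+1}\leq j\leq m_{i+2}$, we conclude that $y_j\geq c_2^2\,y_{m_i}\geq c\,c_2^2/j$.
\end{proof}

\begin{rmk}\label{sharp}
Suppose that Theorem \ref{loj} held with an exponent $\theta>0$ in place of $3/4$, on a bundle as in part (ii). An example is the nonsplit extension of $\mathcal O$ by $\mathcal O$ on an elliptic curve. Then $y_j^{4\theta}\leq C(y_{j-1}^2-y_j^2)$ for large $j$. Summing over $m<j\leq2m$ and using $y_j\asymp1/j$ gives $m^{1-4\theta}\leq Cm^{-2}$. Hence $\theta\geq3/4$.
\end{rmk}

\subsection{The unstable case}\label{unst}
If $E$ is not semistable, then $\delta_m\geq\mu_1-\mu>0$ by \eqref{maj}. Also, $\delta_m\leq C$ and $d_m\leq Cm$ by \eqref{step}. By Proposition \ref{type} and the strict concavity of the logarithm,
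\[
\frac{r\,d_m}m\geq\frac1m\int\log\det(h_0^{-1}\wt h_m)\longrightarrow r\log\tau-\Phi(\vec\mu)>0 .
\]
This proves part (iii) and completes the proof of Theorem \ref{main2}.

\section{The extension to Gauduchon manifolds}\label{s6}

For a Gauduchon metric the degree need not be topological. Section \ref{s3} then does not apply, and we do not obtain the rate $1/m$. The following statements remain true.

\begin{theorem}\label{gau}
Let $E$ be any holomorphic vector bundle over a compact Gauduchon manifold, and let $\lambda<\mu_r$. For every $h_0$, we have $\vec\kappa(K_m)\to\vec\mu$ in $L^2$, and parts {\rm(i)} and {\rm(iii)} of Theorem \ref{main2} hold. If $E$ is semistable but not polystable, then $\delta_m\to0$ and $d_m\to\infty$.
\end{theorem}

\begin{proof}
Sections \ref{s2}, \ref{poly} and \ref{unst} use only the Gauduchon condition, with $h_*$ supplied by \cite{LY}. The same is true of \eqref{ss} and Lemma \ref{nonsplit}, which give the last assertion.
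\end{proof}

\section{Appendix: The Yang-Mills flow}

\begin{theorem}
Let $(E,h_0)$ be a Hermitian holomorphic vector bundle over a compact K\"ahler manifold, and let $A_t$ solve $\pa_tA=-d_A^*F_A$, starting from the Chern connection. There is a unitary connection $A_\infty$ of class $L^2$ such that, for $t\geq1$,
\[
\|\vec\kappa(K_{A_t})-\vec\mu\|_{L^2}\leq C/t,\qquad\|A_t-A_\infty\|_{L^2}\leq Ct^{-1/2}.
\]
If $E$ is semistable, then also $\sup_X|K_{A_t}-\mu I_E|\leq C/t$.
\end{theorem}

\begin{proof}
By \cite{D1}, the flow exists for all time and stays in the complex gauge orbit of $A_0$, and $|K_{A_t}-\mu I_E|$ is a subsolution of the heat equation. In particular, $K_{A_t}$ is uniformly bounded. Let $e(t)=\|K_{A_t}\|^2-|\vec\mu|^2$. By the K\"ahler identities, $-e'(t)$ and $\|\pa_tA\|^2$ are positive constant multiples of $\|\nabla K_{A_t}\|^2$. By \cite{J,S}, $e(t)\to0$.

As in Section \ref{s4}, Theorem \ref{loj} gives $e'\leq-c\,e^{3/2}$ for large $t$, so $e(t)\leq C/t^2$. The first estimate follows from \eqref{excess}. The second follows by summing $\int_t^{2t}\|\pa_sA\|\,ds\leq C\sqrt{t\,e(t)}$ over dyadic intervals. In the semistable case, the heat kernel bound gives $\sup_X|K_{A_{t+1}}-\mu I_E|\leq C\sqrt{e(t)}$.
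\end{proof}

\end{document}
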